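\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\hy}{\mathbb{H}}
\newcommand{\Chat}{\hat{\mathbb{C}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\sides}{\mathcal{S}}
\DeclareMathOperator{\thin}{thin}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\length}{length}

\begin{document}
\title{Uniform compactness for deformations of acylindrical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Thurston proved that $AH(M)$ is compact when $M$ is acylindrical. We show that the compactness is uniform in $M$. The length of a curve in any element of $AH(M)$ is bounded by a multiple of its length in the thick part of the structure with geodesic boundary, and the skinning map has bounded diameter, with constants depending only on the largest genus of a boundary component. The second statement proves a conjecture of Minsky.
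\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

The main theorem of \cite{Th} says that the space $AH(M)$ of hyperbolic $3$-manifolds homotopy equivalent to an acylindrical manifold $M$ is compact. The proof begins with a triangulation of $M$, and it does not tell how large $AH(M)$ is. Since all the flexibility comes from the boundary, one may hope that the interior of $M$ has no bearing on the answer. The usual measure of size is the image of the skinning map $\sigma$, which sends a hyperbolic structure to a point in the Teichm\"uller space of $\partial M$.

\begin{conjecture}[Minsky]\label{minsky}
The Teichm\"uller diameter of the image of the skinning map of an acylindrical manifold $M$ is bounded by a constant depending only on the topological type of $\partial M$.
\end{conjecture}

We will prove this with cusps allowed, and with a constant which does not depend on the number of boundary components. All manifolds are orientable. The \emph{complexity} of a surface of genus $g$ with $p$ punctures is $3g-3+p$.

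\begin{theorem}[Skinning Is Uniformly Bounded]\label{A}
For every $n$ there is a constant $D(n)$ with the following property. If $(M,P)$ is an acylindrical pared manifold, and each component of $\partial M-P$ has complexity at most $n$, then $\sigma(AH(M,P))$ has diameter at most $D(n)$.
\end{theorem}

From there we will obtain a uniform version of the compactness theorem itself. Fix a small Margulis constant $\epsilon$. Let $M_0$ be the hyperbolic structure on $M$ with totally geodesic boundary, the boundary tori being cusps.

\begin{theorem}[AH(Acylindrical) Is Uniformly Compact]\label{B}
For every $g$ there is a constant $K(g)$ with the following property. Let $M$ be a compact hyperbolizable acylindrical manifold whose boundary components have genus at most $g$. For every closed curve $c$ in the $\epsilon$-thick part of $M_0$ and every $N\in AH(M)$, the translation length of $c$ in $N$ is at most $K(g)\length(c)$.
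\end{theorem}

Every free homotopy class meets the thick part, so this bounds all traces and contains the compactness of $AH(M)$. It is not a new proof of compactness, since Thurston's theorem is used in \ref{pinch}.

Thurston's theorem has been reproved and generalized using actions on trees, beginning with Morgan and Shalen \cite{MS}, and the boundedness of the skinning map has been extended to manifolds with cylinders in \cite{BBCM} and \cite{LO}. Those results concern one manifold at a time. Toward conjecture \ref{minsky}, Kent \cite{Ke} bounded the diameter in terms of the volume of $M_0$, and showed that there is no universal bound. Kent and Minsky \cite{KM} treated boundaries with a deep collar and bounded injectivity radius. Bromberg, Kent and Minsky \cite{BKM} obtained a uniform bound along thick Teichm\"uller rays, and Luo and Zhang \cite{LZ} proved the conjecture for reflection groups.

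Bridgeman, Brock and Bromberg \cite{BBB} proved uniform estimates for volume, and conjectured that $M_0$ has a uniformly bilipschitz embedding in every convex cocompact structure on $M$. I do not prove that conjecture: theorem \ref{B} gives only upper bounds for lengths, and only in the thick part of $M_0$. The constants here are not explicit.

Here is the idea. Far out in $AH(M)$, the convex core has a long product region at each boundary component. We shorten these regions from the outside, following geodesics in the curve graphs. Each step is an arbitrarily long deformation of a simpler subsurface, but by induction its total effect at the base of that subsurface's own product region is bounded. The effect then decays like $e^{-d}$ with distance $d$. Because of shortcuts through cusps, $k$ steps in the curve graph may amount to a distance of only $2\log k$. This is enough, since $\sum k^{-2}$ converges.

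Several ingredients are borrowed. The Hodge theory is that of Hodgson and Kerckhoff \cite{HK}. The decay is a form of the inflexibility of Brock and Bromberg \cite{BB}, proved here with Agmon's weights \cite{Ag}. The plan of combining inflexibility with contraction, and of reading the speed of $\sigma$ from a convex surface, comes from \cite{BKM}. Proposition \ref{contract} is a uniform version of McMullen's contraction theorem, and uses his amenability argument \cite{Mc1,Mc2}. The induction on subsurfaces is suggested by the hierarchies of Masur and Minsky \cite{MaMi}.

\section{Skinning and pinching}

Let $(M,P)$ be an acylindrical pared manifold, as in \cite{Th}, which admits a hyperbolic structure. The components of $\partial M-P$ are its \emph{sides}. Let $T(M,P)$ be the product of their Teichm\"uller spaces, with the maximum of the Teichm\"uller metrics. We regard its points as marked hyperbolic structures, and so need not distinguish a surface from its mirror image.

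For each $X\in T(M,P)$ there is a unique geometrically finite group $\Gamma_X$ with conformal boundary $X$ and with parabolics only along $P$. These groups are dense in $AH(M,P)$, by \cite{NS,Oh} and the topological rigidity of acylindrical manifolds. The subgroup $H$ of a side $S$ is quasifuchsian. One component of its domain of discontinuity covers $X_S$. If $B$ is the other, then $\sigma_S(X)=B/H$.

If $\nu$ is a system of disjoint, distinct nonperipheral curves on the sides, then $(M,P\cup\nu)$ is again acylindrical. We call the points of $T(M,P\cup \nu)$ \emph{noded structures}. For these, $H$ still has the invariant component $B$, its other components are components for the whole group, and $\sigma_S$ is defined as before.

\begin{lemma}[Skinning Passes To Limits]\label{limits}
If a sequence of such groups converges algebraically and their surfaces $\sigma_S$ converge to $Y$, then the limit of $H$ has an invariant component with quotient $Y$, oriented oppositely to $S$.
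\end{lemma}
\begin{proof}
The equivariant Riemann maps onto the domains $B$ form a normal family. A limit is nonconstant, since the limit group is nonelementary, and so it is univalent. Its image is an invariant domain of discontinuity with quotient of finite type, hence a whole component.
\end{proof}

Thus a bound for $\sigma$ on $T(M,P)$ defines $\sigma$ on all of $AH(M,P)$, with the same bound.

From now on $n$ is fixed. The words \emph{bounded} and \emph{definite}, and the symbol $O(\,)$, refer to constants depending only on $n$ and on the parameters of the statement at hand. A point of $\hy^3$ is \emph{$\eta$-thick} for a group if every nontrivial element moves it at least $\eta$.

We use the Margulis lemma in the following forms. The points which are moved a bounded distance by each of two noncommuting elements of a torsion-free Kleinian group have definite thickness, and form a set of bounded diameter. At a point of definite thickness, only boundedly many elements have bounded displacement.

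We also need three facts about a Kleinian surface group $H$ of complexity at most $n$, whose punctures are parabolic. The curve graph in complexity one is the Farey graph.
\begin{enumerate}
\item[(F1)] Translation lengths are at most twice the lengths on $B/H$, for an invariant component $B$ (Bers).
\item[(F2)] Every point of the convex hull of the limit set is moved a bounded distance by some nontrivial element of $H$ \cite{Ca,Bo}.
\item[(F3)] A geodesic of the curve graph whose endpoints have bounded translation length stays a bounded distance from curves of bounded translation length \cite[\S3]{Mi}.
\end{enumerate}

Choose $L$ so that every surface of complexity between $1$ and $n$ has a nonperipheral simple geodesic of length at most $L$, and so that any two adjacent vertices of its curve graph both have length at most $L$ in some hyperbolic structure.

A simple geodesic $v$ of length at most $L$ on $X$ has a collar of definite modulus $m_0$. Replace this collar by a cylinder of modulus $m$, and let $m$ run from $m_0$ to $\infty$. This is a \emph{pinching ray}. We allow it to take place on several sides at once. Its velocity is represented by a Beltrami differential $\mu$ of size $O(1/m)$, supported in the middle half of the cylinder. That region has hyperbolic area $O(1/m)$ and is filled by loops of bounded length homotopic to $v$. In particular, on each side,
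\begin{equation}\label{ray}
\|\mu\|_{L^2}=O(m^{-3/2}).
\end{equation}

\begin{proposition}[Pinching Converges]\label{pinch}
A pinching ray converges strongly to the noded structure $X_\infty$ obtained by replacing each cylinder by two punctured disks.
\end{proposition}
\begin{proof}
By Thurston's theorem for pared manifolds, every sequence on the ray has an algebraically convergent subsequence. The surface $X_\infty$ is exhausted by subsurfaces which embed conformally in the surfaces of the ray. As in \ref{limits}, the lifts of these embeddings converge, so $X_\infty$ embeds in the conformal boundary of the limit. It accounts for the whole Euler characteristic of $\partial M$. The limit is therefore geometrically finite with conformal boundary $X_\infty$, and Marden's theorem \cite{Mar} identifies it.

The quotient torus of $v$ contains a cylinder of modulus $m$, so the complex length $\ell+i\theta$ of $v$ satisfies $\ell/(\ell^2+\theta^2)\to\infty$. For a geometrically finite limit, this condition gives strong convergence, together with convergence of the limit sets and of the thick parts of the convex cores \cite{Mc3}.
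\end{proof}

A \emph{path} will mean a concatenation of finitely many pieces. Each piece is either a smooth arc in some $T(M,P\cup\nu)$, or a pinching ray together with its limit, traversed in either direction.

\section{The geometry of faces}

Let $G$ be a torsion-free geometrically finite Kleinian group. A \emph{face} $F$ consists of a subgroup $H$ and a simply connected invariant component $B$ for $H$, such that $Y=B/H$ has complexity between $1$ and $n$, and all the other components for $H$ are components for $G$. These others are the \emph{upper components}. An element of $H$ is \emph{peripheral} if it represents a loop around a puncture of $Y$.

A \emph{system} of faces is a $G$-invariant collection with finitely many orbits, in which $H$ is the stabilizer of $F$, and such that
\begin{enumerate}
\item[(a)] distinct faces have no upper component in common;
\item[(b)] $H$ contains the centralizer in $G$ of each of its nontrivial elements;
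\item[(c)] a nonperipheral element of $H$ belongs to no other face, and a peripheral element belongs to at most one other.
\end{enumerate}
Acylindricity provides two examples. In the first, $G$ is a possibly noded structure on $(M,P)$, and the faces come from a set of sides. In the second, $G$ is the subgroup of a side $S$ on which a curve $v$ has been pinched, and the faces come from the components of $S-v$ of positive complexity.

Let $C_F$ be the convex hull of $\Chat-B$, and let $\Sigma_F$ be its boundary. Then $\Sigma_F/H$ is a pleated surface, uniformly bilipschitz to $Y$ \cite{EM}. The set $C_F$ is the union of the \emph{core}, which is the hull of the limit set of $H$, and the \emph{upper ends}, which are the unions of the open half-spaces over round disks in the upper components. The upper ends of $F$ are disjoint from $C_{F'}$ when $F'\neq F$.

Our estimates will hold only at thick points, so we cover up the thin parts of $\Sigma_F$. For $h\in H$, let $\thin(h)$ be the tube or horoball of points moved at most $\epsilon$ by a nontrivial power of $h$. Let $K_F$ be the closed convex hull of $C_F$ and of all the sets $\thin(h)$ with $h$ nonperipheral. These sets are convex and, when nonempty, meet $C_F$. Hence $K_F$ lies within a universal distance $\delta$ of their union with $C_F$. Write $N_r$ for an $r$-neighborhood, and call the closure of $N_2(K_F)-K_F$ the \emph{shell}. Define
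\[
U_R(F)=\{x : d(x,\partial K_F)\le R,\ x\text{ is }e^{-R}\text{-thick for }H\}.
\]

The peripheral cusps are simple. Use upper half-space coordinates $(z,t)$ in which a primitive peripheral element is $z\mapsto z+1$, and $\{\im z>0\}$ is the largest upper half-plane in $B$. If a half-space over a disk in $B$ contains $(z,t)$ with $t>1/2$, then the translates of the disk cover the horizontal line through $z$. Since $B$ is simply connected, $\im z>0$. So above height $1/2$, the set $C_F$ is just $\{\im z\le0\}$.

Fix a universal $t_0$ so large that the horoball $\{t>t_0\}$ embeds modulo its stabilizer and is far from all the nonperipheral sets $\thin(h)$. In this horoball the shell lies in a wedge $0\le\im z\le O(t)$. Fix $R_0$ so that $U_{R_0}(F)$ contains all of the shell except the parts above height $2t_0$ in these horoballs.

\begin{lemma}[Skin Is Thick]\label{thick}
Every point of $U_R(F)$ is moved a bounded distance by a nonperipheral element of $H$, and has definite thickness for $G$.
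\end{lemma}
\begin{proof}
Such a point $x$ is a bounded distance from a nonperipheral set $\thin(h)$, or from a point of $\Sigma_F$ of definite thickness. Either case gives the element. An element of $G$ which moves $x$ very little must commute with it, and so lies in $H$ by (b). But $x$ is $e^{-R}$-thick for $H$.
\end{proof}

The sets $K_F$ may overlap, but not by much. Say that $x$ is \emph{$\rho$-deep} in a set if the set contains the ball of radius $\rho$ about $x$.

\begin{lemma}[Faces Barely Overlap]\label{overlap}
Let $x$ be $\eta$-thick for $G$.
\begin{enumerate}
\item[(i)] Only boundedly many of the sets $K_F$ come within distance $r$ of $x$.
\item[(ii)] If a nonperipheral element of the face $F$ moves $x$ at most $\ell$, then $x$ is only boundedly deep in $K_{F'}$, for every $F'\ne F$.
\item[(iii)] If $x$ is not in the interior of $C_F$, it is only boundedly deep in $K_F$.
\end{enumerate}
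\end{lemma}
\begin{proof}
(i) The point $x$ lies in an upper end of at most one face. Any other face in question has its core, or one of its thin parts, near $x$. By (F2) it has a nontrivial element of bounded displacement at $x$. There are boundedly many such elements, and each belongs to at most two faces.

(ii) Let $h$ be the element. If $x$ is $\rho$-deep in $K_{F'}$, then $x\in K_{h^jF'}$ for $0\le j\le\rho/\ell$. These faces are distinct by (c), so (i) bounds $\rho$.

(iii) Go a further distance $\rho>\delta$ along a normal ray to $C_F$ through $x$. If the point $y$ so reached is in $K_F$, it is within $\delta$ of some $\thin(h)$, and a nontrivial element of $H$ moves it a bounded distance. Nearest point retraction to $N_{d(x,C_F)}(C_F)$ is equivariant, takes $y$ to $x$, and contracts by $O(e^{-\rho})$ near $y$. Therefore $\eta=O(e^{-\rho})$.
\end{proof}

Let $I_R$ be the set of points which are $e^{-R}$-thick for $G$ and not $R$-deep in any $K_F$. By the last two lemmas, $U_R(F)\subset I_{R'}$ for a bounded $R'$. Conversely, $I_R\cap N_2(K_F)\subset U_R(F)$ when $R\ge2$.

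For a nonperipheral simple curve $v$ on $Y$, let $k(v)$ be its distance in the curve graph from a shortest curve of $Y$.

\begin{proposition}[Far Curves Are Far Away]\label{far}
Let $Q=\hy^3/H$. Suppose that either
\begin{enumerate}
\item[(i)] $x$ lies on the boundary of an upper end of $Q$, and $v$ has a loop of length at most $\ell$ through $x$; or
\item[(ii)] $v$ is pinched, and $x$ lies in the image of $U_R(W)$, where $W$ is a face coming from a component of $Y-v$.
\end{enumerate}
Then the distance $d$ in $Q$ from $x$ to the image of $U_R(F)$ is at least $2\log(1+k(v))-O(1)$.
\end{proposition}
\begin{proof}
Both $x$ and $U_R(F)$ avoid definite neighborhoods of the peripheral cusps of $Q$. Pushing a shortest arc between them out of these neighborhoods gives an arc of length $O(e^{d/2})$. Prolong it a bounded distance at one end, until it leaves $C_F/H$.

Prolong the other end into an upper end. In case (i) this takes no effort. In case (ii), the point $x$ is near $\Sigma_W$ or near a thin part which meets $\Sigma_W$. Go to $\Sigma_W$, follow it into the cusp of $v$, and cross that cusp to an upper end.

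The resulting arc $A$ avoids definite neighborhoods of the peripheral cusps. For any fixed small $\eta$, it is covered by $O(e^{d/2})$ sets, each a unit ball or a component of the $\eta$-thin part. Consequently the loops of any bounded length which meet $A$ represent only $O(e^{d/2})$ primitive conjugacy classes.

By (F1) and (F3), there are simple curves $u_j$ of bounded length in $Q$, as far apart in the curve graph as we please, whose number is at least a definite multiple of $k(v)$, less a constant. At most one is parabolic, and we discard it. Realize each $u_j$ by a pleated surface. This surface is properly homotopic to $\Sigma_F/H$ within the convex core, so it meets $A$. Through the point of intersection it has a loop of bounded length which is freely homotopic to a nonperipheral simple curve. That curve meets $u_j$ a bounded number of times, so the curves obtained for different $j$ are distinct. Hence $k(v)=O(e^{d/2})$.
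\end{proof}

The next fact is the reason that the number of sides will not matter.

\begin{lemma}[Short Loops Are Summable]\label{summable}
Let $p$ be a point of a complete hyperbolic $3$-manifold. The integral of $e^{-2d(p,x)}$, over all points $x$ lying on essential loops of length at most $\ell$, is bounded in terms of $\ell$.
\end{lemma}
\begin{proof}
Lift to the Dirichlet domain centered at $p$, and let $r$ be nearest point retraction from $\Chat$ to this convex set. Each $x$ in question is within $\ell$ of a boundary point $y$ of the domain. If $w\in\Chat$ is seen from $y$ within a fixed small angle of an outward normal, then $d(r(w),y)\le1$. So the set of $w$ with $d(r(w),x)\le\ell+1$ has definite visual measure from $x$. From $p$, its visual measure is at least a definite multiple of $e^{-2d(p,x)}$. Integrate over $x$ and exchange the integrals. Each $w$ contributes at most the volume of a ball of radius $\ell+1$.
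\end{proof}

\section{Harmonic forms}

Let $\g=\mathfrak{sl}_2(\mathbb C)$ be the holomorphic vector fields on $\Chat$, or equivalently the Killing fields on $\hy^3$. The visual metric from $x$ gives a Hermitian norm on $\g$. We work with invariant $\g$-valued forms on $\hy^3$, that is, with forms in the associated flat bundle over a complete quotient. Put $\D=d+d^*$.

The formula of Matsushima and Murakami \cite{MM} (see \cite[\S1]{HK}) writes $\D^2$ as a nonnegative operator plus an algebraic term. We need the exact size of that term. Let $J_1,J_2,J_3$ be the actions on $\g$ of orthogonal unit translations at a point. They are the standard Hermitian matrices of spin one. On a $1$-form with components $a_i$, the algebraic term is the quadratic form
\[
\sum_{i<j}|J_ia_j-J_ja_i|^2+\Big|\sum_iJ_ia_i\Big|^2 .
\]
Its eigenvalues are $1$, $3$ and $4$, on the summands of $\mathbb C^3\otimes\mathbb C^3$ of dimensions $5$, $3$ and $1$. Thus $\|\D a\|\ge\|a\|$ for $1$-forms, and by duality for $2$-forms.

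It follows that $\D^2$ is invertible on $L^2$ in these degrees. Every closed $L^2$ $1$-form is therefore exact. Moreover, for each closed $2$-form $s$ of compact support there is a $1$-form $a$ with
\begin{equation}\label{solve}
da=-s,\qquad d^*a=0,\qquad\|a\|\le\|s\|.
\end{equation}

For a Lipschitz function $u\geq0$, the difference $\D(ua)-u\D a$ has pointwise norm $|du||a|$. Expanding $\|\D(ua)\|^2\ge\|ua\|^2$ gives
\begin{equation}\label{weight}
\int(u^2-|du|^2)|a|^2\le\int u^2|\D a|^2+2u|du||\D a||a|,
\end{equation}
provided that $ua$, $|du|a$ and $u\D a$ are in $L^2$. With $u=e^{-d(\cdot,A)}$ this becomes
\begin{equation}\label{decay}
\int_A|a|^2\le\int e^{-2d(\cdot,A)}\big(|\D a|^2+2|\D a||a|\big).
\end{equation}
At a point $p$ of definite thickness, elliptic regularity gives
\begin{equation}\label{elliptic}
|a(p)|=O\Big(\|a\|_{L^2(N_1(p))}+\sup_{N_1(p)}|\D a|\Big).
\end{equation}

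We recall the visual extension of Ahlfors, Thurston and Reimann. Given a bounded Beltrami differential $\mu$, solve $\bar\partial V=\mu$ on $\Chat$. Let $\zeta(x)\in\g$ be the orthogonal projection of $V$ to $\g$ in the visual $L^2$ metric from $x$, and put $\omega_\mu=d\zeta$. If $\mu$ is invariant, so is $\omega_\mu$, and its cohomology class is the velocity of the representation under the deformation $\mu$.

Under the stabilizer of $x$, the vector fields on $\Chat$ split into irreducible summands of dimensions $3,5,7,\dots$, each occurring once, and the first is $\g$. The maps $V\mapsto d\zeta(x)$ and $V\mapsto d^*d\zeta(x)$ are equivariant and kill $\g$. By Schur's lemma, the second vanishes, and the first depends only on the summand of dimension $5$. Hence
\begin{equation}\label{visual}
\D\omega_\mu=0,\qquad|\omega_\mu(x)|=O\Big(\int|\mu|\,dm_x\Big),
\end{equation}
where $m_x$ is visual measure.

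If $\mu$ is invariant under $z\mapsto z+1$, we may take $V$ periodic and $O(1+|\im z|)$. Then $\zeta$ is an invariant primitive of $\omega_\mu$ on the horoball, and it is bounded on the wedge described above. Any other invariant primitive differs from it by a multiple of $\partial_z$, and is bounded there too.

\section{The speed of a face}

For a face $F$, let $\omega_F$ be the form associated to the part of $\mu$ on the upper components of $F$. Define the \emph{speed}
\[
b_R(F,\mu)=\inf_\Omega\Big(\sup_{U_R(F)}|\Omega|+\|\Omega\|_{L^2(U_R(F)/H)}\Big),
\]
where $\Omega$ ranges over the smooth closed forms on $\hy^3/H$ cohomologous to $\omega_F$. This depends only on the face and on $\mu$, and not on $G$. It measures how much of the deformation gets through to the bottom of the product region.

\begin{proposition}[Speeds Control The Interior]\label{glue}
Let $\mu$ be $G$-invariant and supported on the upper components of a system of faces. For each $R\ge R_0$ there is a bounded $R'$ with the following property. If $b>b_{R'}(F,\mu)$ for all $F$, then $\omega_\mu$ is cohomologous to a closed form $\tau+a$, with $\tau=\sum_F\tau_F$, such that
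\begin{enumerate}
\item[(i)] $\tau_F$ is supported in $N_2(K_F)$ and $d\tau_F$ is supported in $U_{R_0}(F)$, and both have supremum and $L^2$ norm $O(b)$ on $U_R(F)/H$;
\item[(ii)] $a$ is the solution of \eqref{solve} for $s=d\tau$;
\item[(iii)] $|\tau+a|=O(b)$ on $I_R$.
\end{enumerate}
\end{proposition}
\begin{proof}
All choices are made equivariantly. Choose forms $\Omega_F=\omega_F-d\psi_F$ of norm less than $b$. Let $\chi_F$ be a smooth function with bounded gradient, equal to $1$ on $N_1(K_F)$ and to $0$ outside $N_2(K_F)$.

On each peripheral horoball, $\Omega_F$ has an invariant primitive $\xi_F$. We can make it $O(b)$ at the point $(0,t_0)$. Indeed, the primitive which vanishes there has period $O(b)$. The period lies in the image of $\mathrm{Ad}(z+1)-1$, so it is removed by adding a constant of size $O(b)$. If $R'$ is large, then $\xi_F=O(b)$ on the part of the wedge which lies in $U_R(F)$. Let $\theta_F$ be a fixed function of height in these horoballs, equal to $0$ below $t_0$ and to $1$ above $2t_0$, and extend it by zero. Put
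\[
\tau_F=\chi_F\Omega_F+\theta_F\xi_F\,d\chi_F,\qquad\text{so that}\qquad
d\tau_F=d\chi_F\wedge\big(\Omega_F-d(\theta_F\xi_F)\big).
\]
This proves (i). The form $s=d\tau$ has compact support modulo $G$, and we define $a$ by (ii).

To identify the class of $\tau+a$, write
\[
\omega_\mu-\tau-a=d\Big(\sum\chi_F\psi_F\Big)+\Big[\sum(1-\chi_F)\omega_F-\sum(\psi_F+\theta_F\xi_F)d\chi_F-a\Big].
\]
The bracket is closed, so it suffices to see that it is in $L^2$. By \eqref{visual} the first sum is bounded. Suppose $x$ is at distance $\rho$ from the convex core of $G$, in the end over a component $D$. If $D$ is an upper component of $F$, then $\chi_F(x)=1$. So the first sum involves only the visual measure of $\Chat-D$, which is $O(e^{-2\rho})$, while volume grows at most like $e^{2\rho}$. In the second sum, $\psi_F+\xi_F$ is an invariant primitive of $\omega_F$ in each cusp. Hence that sum is bounded, and it is supported on a set of finite volume.

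It remains to prove (iii). By \ref{thick} and \ref{overlap}(i), we have $|s|=O(b)$ everywhere and $|\tau|=O(b)$ on $I_R$. Let $\alpha$ be the maximum of $|a|$ on the support of $s$. Apply \eqref{decay} to the unit ball about a point $p$ of definite thickness. Every point of the support of $s$ lies on an essential loop of bounded length, so \ref{summable} and \eqref{elliptic} give
\[
|a(p)|^2=O(b^2+b\alpha).
\]
Taking $p$ in the support of $s$ shows that $\alpha=O(b)$. Then taking $p\in I_R$ finishes the proof.
\end{proof}

\begin{proposition}[Speeds Control Skinning]\label{skin}
There is a bounded $R_1$ such that, for $\mu$ as in \ref{glue}, the Teichm\"uller norm of the velocity of each surface $Y$ of the system is $O(\max_Fb_{R_1}(F,\mu))$.
\end{proposition}
\begin{proof}
Let $Y=B/H$ belong to the face $F$, and let $b$ exceed the maximum. Since $U_R(F)\subset I_{R'}$, proposition \ref{glue} gives a closed form $\Omega$, cohomologous to $\omega_\mu$, which is $O(b)$ on $U_R(F)$ for any fixed $R$ we choose. Subtracting $d(\theta_F\xi)$, with $\xi$ a primitive in the cusps as above, we make it vanish high in the cusps. It is then $O(b)$ on all of $\partial K_F$.

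Write $\Omega=d\zeta$, where $\zeta$ has the same cocycle for $H$ as the vector field $V$ with $\bar\partial V=\mu$. Let $r:B\to\partial K_F$ be nearest point retraction, and define a vector field on $B$ by
\[
V'(z)=\zeta(r(z))(z).
\]
Elements of $\g$ are holomorphic, so $\bar\partial V'$ involves only $\Omega\circ dr$. The derivative of $r$ at $z$ is universally bounded in the visual metric from $r(z)$. Hence $|\bar\partial V'|=O(b)$.

The difference $V-V'$ descends to $Y$. It grows at most linearly in $\im z$ in each cusp, where integrable holomorphic quadratic differentials decay exponentially. By Stokes' theorem, $\mu|_B$ and $\bar\partial V'$ define the same tangent vector at $Y$.
\end{proof}

Now we need two upper bounds for speeds.

\begin{proposition}[Subfaces Act Weakly]\label{sub}
Suppose that the curve $v$ is pinched on the face $F$, and that $\mu$ is supported on the components of $Y-v$ of positive complexity. Let $W$ range over the corresponding faces. For each $R$ there is a bounded $R'$ such that
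\[
b_R(F,\mu)=O\Big((1+k(v))^{-2}\max_Wb_{R'}(W,\mu)\Big).
\]
\end{proposition}
\begin{proof}
Let $A$ be the unit neighborhood of $U_R(F)$. Since $K_W\subset K_F$, we have $A\cap N_2(K_W)\subset U_{R''}(W)$ for a bounded $R''\ge R_0$. Apply \ref{glue} with $G=H$ and parameter $R''$, and with any $b$ exceeding the maximum.

There are at most two orbits of faces $W$. By \ref{overlap}(i), the supremum and $L^2$ norm of $\tau$ on $A/H$ are $O(b)$, and the same holds for $s$ on all of $\hy^3/H$. Thus $\|a\|=O(b)$. With \eqref{elliptic}, this settles the case in which $k(v)$ is bounded.

By \ref{far}(ii), the distance from $A$ to the sets $U_{R''}(W)$ is at least $2\log(1+k(v))-O(1)$. For large $k(v)$, therefore, $\tau$ vanishes on $A$, and \eqref{decay} gives
\[
\int_{A/H}|a|^2=O\big((1+k(v))^{-4}b^2\big).
\]
The supremum on $U_R(F)$ is bounded by \eqref{elliptic}.
\end{proof}

\begin{proposition}[Speed Is Bounded By Energy]\label{energy}
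Suppose that $F$ has a single upper component $D$, and let $X=D/H$. Then $b_R(F,\mu)=O(\|\mu\|_{L^2(X)})$. If every point of the support of $\mu$ on $X$ lies on a loop of bounded length homotopic to $v$, then
\[
b_R(F,\mu)=O\big((1+k(v))^{-2}\|\mu\|_{L^2(X)}\big).
\]
\end{proposition}
\begin{proof}
Let $A\subset Q=\hy^3/H$ be the unit neighborhood of the image of $U_R(F)$. Apply \eqref{weight} to $\omega_F$. For $u$ take $e^{-d(\cdot,A)}$ times a cutoff, which drops linearly from $1$ to $0$ in the layer $E_\rho$ at distance between $\rho$ and $\rho+1$ from the convex core. For large $\rho$ we get
\[
\int_A|\omega_F|^2\le4\int_{E_\rho}e^{-2d(\cdot,A)}|\omega_F|^2 .
\]
Parametrize $E_\rho$ by the rays from $r(w)$ to $w$, where $w$ is in the conformal boundary and $r$ is retraction to the core. The volume element is $O(e^{2\rho})$ times the hyperbolic area element in $w$. By \eqref{visual} and Fatou's theorem, $\limsup|\omega_F|$ along almost every ray is $O(|\mu(w)|)$ for $w\in X$, and is $0$ for $w\in Y$.

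The set $A$ is within a bounded distance of the convex hull of $\Chat-D$. So on the ray to $w\in X$, the distance to $A$ is at least $\rho+d(r(w),A)-O(1)$. Dominated convergence gives
\[
\int_A|\omega_F|^2=O\Big(\int_X|\mu|^2e^{-2d(r(w),A)}\Big).
\]
Now use \eqref{elliptic}. For the second assertion use also \ref{far}(i), which applies because $r$ is uniformly Lipschitz for the hyperbolic metric of $D$ \cite{EM}.
\end{proof}

\section{Proof that skinning is uniformly bounded}

Let $\sides$ be a set of sides of $(M,P)$, with complexities between $1$ and $n$. The other sides may be arbitrary, and their conformal structures will be held fixed.

\begin{proposition}[Skinning Contracts Uniformly]\label{contract}
There is a constant $\kappa(n)<1$ such that $\|d\sigma_S(\mu)\|\le\kappa\|\mu\|_\infty$ at every point of $T(M,P)$, whenever $S\in\sides$ and $\mu$ is supported on $\sides$.
\end{proposition}
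\begin{proof}
Let $q$ be a holomorphic quadratic differential of norm $1$ on $Y=\sigma_S(X)$. The components for $\Gamma_X$ which lie in $B$ project to disjoint subsurfaces of $Y$. Each of these covers a side, and has trivial or cyclic fundamental group by (c). Push $q$ and $|q|$ forward to the sides in $\sides$, obtaining a differential $p$ and an area form $e\ge|p|$. Then $\int e\le1$ and $\int_Y\mu q=\int\mu p$. We must show that $\int|p|\le\kappa$.

By \ref{skin} and \ref{energy}, the norm of $d\sigma_S(\mu)$ is bounded by a multiple of the largest $L^2$ norm of $\mu$ on a side. Apply this to $\bar p/|p|$ restricted to the thin parts. For a definite thickness parameter the thin part of each side has small area, and we find that $\int_{\thin}|p|\le1/4$.

We claim that for every $\eta>0$, on each component $X'$ of the thick part of a side $X_{S'}$,
\begin{equation}\label{cancel}
\int_{X'}|p|\le O(\eta)\int_{X_{S'}}e+C(\eta)\int_{X_{S'}}(e-|p|).
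\end{equation}
In the universal cover, take a ball $U$ of bounded radius, centered over $X'$, whose image contains $X'$. Take noncommuting deck transformations $f_1,f_2$ which move its center a bounded distance. Let $\Delta$ be a concentric ball of bounded radius containing the unit neighborhood of $U\cup f_1U\cup f_2U$. It projects with bounded multiplicity. If $\int_U|p|\le\eta\int_\Delta|p|$, the claim is clear, so assume the opposite.

On $\Delta$, write $p=\sum q_i$ as a sum over the sheets of the covering. For $j=1,2$,
\[
\Big|\int_{f_jU}|q_i|-\int_U|q_i|\Big|\le\eta\int_\Delta|q_i|+C(\eta)\int_\Delta\big(|q_i|-\mathrm{Re}(q_i\bar p/|p|)\big).
\]
If no constant $C(\eta)$ worked, we could normalize $p$ and $q_i$ in $L^1(\Delta)$ and take a locally uniform limit of counterexamples. The limit of $p$ is nonzero, by our assumption. The limit of $q_i/p$ is meromorphic and nonnegative, hence constant. Since $\int_{f_jU}|p|=\int_U|p|$, the left side tends to $0$, which is a contradiction.

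The free group $\langle f_1,f_2\rangle$ permutes the sheets with trivial or cyclic stabilizers. Its Schreier graph is $4$-valent with at most one cycle in each component, so a finite set of $m$ vertices has at least $2m$ boundary edges. Consequently $\sum_i\int_U|q_i|$ is at most the sum of the left sides above, over all $i$ and $j$. This proves \eqref{cancel}.

Each side has boundedly many thick components. Summing \eqref{cancel} with $\eta$ small gives $\int|p|\le1/2+C(1-\int|p|)$ for a bounded $C$, as required.
\end{proof}

A path \emph{moves $\sides$} if it pinches and deforms only the sides in $\sides$. It has \emph{$R$-length at most $C$} if there is a positive function $\beta$, continuous on the interior of each piece, with $\int\beta\le C$, which at each time bounds $b_R(F,\mu)$ for all faces coming from $\sides$. Here $\mu$ represents the velocity. By \ref{skin} and \ref{limits}, if $R\ge R_1$, then along such a path each $\sigma_S$ with $S\in\sides$ moves continuously and travels a distance $O(C)$.

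\begin{theorem}[Short Paths Exist]\label{paths}
For all $n$ and $R$ there is a constant $C(n,R)$ such that any two points of $T(M,P)$ which agree off $\sides$ are joined by a path which moves $\sides$ and has $R$-length at most $C(n,R)$.
\end{theorem}
\begin{proof}
We use induction on $n$, for all $(M,P)$, $\sides$ and $R$ at once. For $n=0$ there is nothing to move. We may assume that $R\ge R_1$. Let $f(X)$ be obtained from $X$ by replacing $X_S$ with $\sigma_S(X)$ for each $S\in\sides$. The main task is to join $X$ to $f(X)$.

For each $S\in\sides$, choose a geodesic $v_0,\dots,v_{k_S}$ in the curve graph of $S$, from a shortest curve of $\sigma_S(X)$ to a shortest curve of $X_S$. Put $Z_0=\sigma_S(X)$ and $Z_{k_S+1}=X_S$. For $1\le k\le k_S$, choose a structure $Z_k$ on $S$ in which $v_{k-1}$ and $v_k$ have length at most $L$.

We proceed in stages, with $k$ decreasing from $\max k_S$ to $0$. In stage $k$, every side with $k_S\ge k$ goes from $Z_{k+1}$ to $Z_k$, and the others stand still. The stage has three parts.
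\begin{enumerate}
\item Follow the pinching ray for the curves $v_k$, starting at the surfaces $Z_{k+1}$.
\item Move among the structures in which the $v_k$ are pinched, to the limit of the pinching ray which starts at the surfaces $Z_k$.
\item Follow this second ray backward.
\end{enumerate}
The two limits differ only on the components of the surfaces $S-v_k$, which have complexity less than $n$. So for the second part we can use the inductive hypothesis, with the parameter $R'$ of \ref{sub}.

By \eqref{ray}, \ref{energy} and \ref{sub}, there is a function $\beta_k$ of bounded integral such that throughout stage $k$, the speed of each moving side is at most
\[
(1+k(v_k))^{-2}\beta_k .
\]
Here $k(v_k)$ is measured from a shortest curve of the \emph{current} skinning surface. In particular, every stage has bounded $R$-length.

As long as each $\sigma_S$ is within distance $1$ of its initial position, $k(v_k)\ge k-O(1)$, and stage $k$ has $R$-length $O(k^{-2})$. Choose a bounded $k_0$ so large that these estimates, summed over $k\ge k_0$, allow each $\sigma_S$ to travel less than $1$. Then there can be no first time during these stages at which some $\sigma_S$ reaches distance $1$ from its initial position. The estimates therefore hold for all $k\ge k_0$. Only $k_0$ stages remain, so the whole path from $X$ to $f(X)$ has bounded $R$-length.

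It follows that $d(f(X),f^2(X))=O(1)$. Do the same for the second point $X'$. By \ref{contract},
\[
d(f(X),f(X'))\le O(1)+d(f^2(X),f^2(X'))\le O(1)+\kappa\,d(f(X),f(X')),
\]
so $f(X)$ and $f(X')$ are a bounded distance apart. Join them by a Teichm\"uller geodesic, which has bounded $R$-length by \ref{energy}.
\end{proof}

\begin{proof}[Proof of theorem \ref{A}]
Apply \ref{paths} with $R=R_1$, taking for $\sides$ all the sides of positive complexity. This bounds the diameter of $\sigma(T(M,P))$. The bound extends to $AH(M,P)$ by density and \ref{limits}.
\end{proof}

One cannot go further and bound $\sigma_S$ in terms of $S$ alone.

\begin{proposition}[Other Sides Matter]
Let $S$ be a closed side of an acylindrical manifold $M$. There are finite covers of $M$, to which $S$ lifts homeomorphically, for which the image of $\sigma_S$ has arbitrarily large diameter.
\end{proposition}
\begin{proof}
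Fix $\Gamma=\Gamma_X$, with face $(H,B)$ at $S$. Any $Y\in T(S)$ is given by an $H$-invariant Beltrami coefficient $\nu$ on $B$. Let $A$ be an $H$-invariant set in $B$, contained in the domain of discontinuity of $\Gamma$ and compact modulo $H$. The elements $\gamma\notin H$ with $\gamma A\cap A\ne\emptyset$ form finitely many double cosets of $H$. Since $H$ is separable \cite{LN}, some subgroup $\Gamma'\supset H$ of finite index avoids them all.

Thus $\nu|_A$ extends to a $\Gamma'$-invariant coefficient of no greater norm. The limit set has measure zero, so as $A$ grows, these coefficients converge to $\nu$ almost everywhere on $B$. The images of $\sigma_S$ for the covers therefore approach $Y$, and they all contain $\sigma_S(X)$.
\end{proof}

\section{Proof that AH(M) is uniformly compact}

We turn to theorem \ref{B}. Now $P$ consists of the boundary tori, the sides are closed, and no element of a face is peripheral. Let $n=3g-3$, and let $X_0$ be the structure whose convex core is $M_0$, so that $\sigma(X_0)=\partial M_0$. By density we may assume that $N$ is given by some $\Gamma_X$.

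Let $\gamma\neq1$ be represented by the given curve. If $\gamma$ belongs to a face, the result follows from theorem \ref{A} and (F1). We assume it does not. By (b), it then permutes the faces freely.

We would like to carry the curve along a path from $X_0$ to $X$. Proposition \ref{glue} allows this so long as the curve does not sink deep into the product regions, and from time to time we must lift it out. To keep the cost of doing so bounded, we carry along a record of how it crosses the surfaces $\Sigma_F$.

By theorem \ref{A}, at each time on any path there is an equivariant map $\phi:\partial\tilde M_0\to\hy^3$ which takes each plane onto the corresponding $\Sigma_F$, and is $\lambda$-bilipschitz for the path metric. The constant $\lambda$ depends only on $g$.

Choose a small $\eta_0$, and call an element of a boundary group \emph{short} if its translation length on $\partial\tilde M_0$ is less than $\eta_0$. Let $S_0\subset\partial\tilde M_0$ be the $\eta_0$-thick part. Let $S_1\subset S_0$ be the set of points which every short element moves at least $\epsilon/2\lambda$. Then $S_1$ contains the preimage under $\phi$ of the $\epsilon/2$-thick part, and $S_0$ retracts to $S_1$ by a Lipschitz map with bounded tracks.

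By the Margulis lemma there is an $\eta_1>0$, independent of $\eta_0$, such that short elements move points of $\phi(S_1)$ at least $\eta_1$. We may also assume that points of $\Sigma_F\cap C_{F'}$, for $F\neq F'$, are $\eta_1$-thick, since by (F2) they are moved a bounded distance by elements of both faces. Fix $\eta_0$ with $2\lambda\eta_0<\min(\eta_1,\epsilon/2)$. By \ref{overlap}(i) and the Margulis lemma:
\begin{itemize}
\item[($*$)] the preimage in $S_0$ of any unit ball of $\hy^3$ is covered by a bounded number of unit disks.
\end{itemize}

All chains below have coefficients mod $2$ and are in general position. A \emph{marked cycle} is a pair $(c,c^*)$ of $\gamma$-invariant $1$-chains, compact modulo $\gamma$, with the following properties. The chain $c$ is a cycle in the $\epsilon/2$-thick part of $\hy^3$, and is nonzero in $H_1(\hy^3/\langle\gamma\rangle;\mathbb Z/2)$. The chain $c^*$ lies in $S_1$, and $\partial c^*=\phi^{-1}(c)$. The \emph{size} of the pair is the least number of unit balls and disks whose $\gamma$-translates cover $c$ and $c^*$.

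At $X_0$, the given curve yields a marked cycle with $c^*=0$, whose size is bounded by a multiple of its length. At any time, the translation length of $\gamma$ is at most twice the size of any marked cycle, since the balls contain a chain joining one of them to a translate, using each orbit at most once.

Let $J_r$ be the set of $e^{-r}$-thick points which are not $r$-deep in any $C_F$. It is compact modulo the group, and by \ref{overlap}(iii) it lies in $I_{r'}$ for a bounded $r'$.

\begin{lemma}[Cycles Can Be Lifted Out]\label{lift}
There is a bounded $r$ such that any marked cycle of size $m$ can be replaced by one of size $O(m)$ whose first chain is $\epsilon$-thick and lies in $J_r$.
\end{lemma}
\begin{proof}
Let $c^*_F$ be the part of $c^*$ in the plane of $F$. Then $z_F=(c\cap C_F)+\phi(c_F^*)$ is a finite cycle in $C_F$. Put $c'=c+\sum_Fz_F$. This cycle is homologous to $c$. Its support consists of $\phi(c^*)$, of points of $c$ in none of the $C_F$, and of points of $c$ in at least two of them. A point of the last kind lies in the cores of the faces concerned. By (F2) and \ref{overlap}(ii), all these points lie in $J_r$ for a bounded $r$.

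By \ref{overlap}(i), the cycles $z_F$ are covered by $O(m)$ unit balls in all, modulo $\gamma$. Cone off $z_F$ separately over each component of the union of its balls. By the linear isoperimetric inequality of $\hy^3$, we obtain $2$-chains $Z_F\subset C_F$ with $\partial Z_F=z_F$, covered by $O(m)$ unit balls in all.

After a slight push, $c+z_F$ misses $\Sigma_F$. So in the plane of $F$, the preimage of $c'$ bounds the preimage of $\sum_{F'\ne F}Z_{F'}$. This chain lies in $S_0$ by the choice of $\eta_0$, and by ($*$) these chains are covered by $O(m)$ disks.

Finally, push $c'$ radially out of the $\epsilon$-thin part. The tracks are bounded, so $r$ grows by a bounded amount. Short elements move the points on these tracks at least $\min(\eta_1,\epsilon/2)$, so the preimage of the homotopy lies in $S_0$. Add it to the chain just constructed, and retract to $S_1$.
\end{proof}

\begin{lemma}[Cycles Can Be Carried]\label{carry}
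There are constants $R$ and $\vartheta>0$, depending only on $g$, with the following property. Along a path of $R$-length at most $\vartheta$, a marked cycle of size $m$ at the initial time gives a marked cycle of size $O(m)$ at the final time.
\end{lemma}
\begin{proof}
First apply \ref{lift}. Increase $r$ so that $J_r$ contains the $2$-neighborhoods of $c$ and of $\phi(S_0)$. We will choose $r'$ in terms of $r$, then $r''$ in terms of $r'$, then $R$, and finally $\vartheta$.

By \ref{glue}, if $R$ is large, the velocity of the path is represented by a closed form which is $O(\beta)$ on $J_{r''}$. A partition of unity in time makes these forms vary smoothly within each piece. If $\zeta$ is a primitive whose cocycle is the velocity of the representation, then the flow $\Phi$ of the vector field $x\mapsto\zeta(x)(x)$ intertwines the representations. On $J_{r''}$ it changes lengths at a logarithmic rate $O(\beta)$. At the finitely many ends of pinching rays, we cross a short interval of time by the nearly isometric embeddings provided by \ref{pinch}, with total distortion as small as we like.

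We claim that a trajectory $x$ starting in $J_r$ stays in $J_{r'}$. While it does so, segments of bounded length from $x$ lie in $J_{r''}$. For small $\vartheta$, any bounded displacement $d(x,hx)$ therefore changes by a factor of at most $2$. In particular, $x$ remains $e^{-r}/2$-thick.

Suppose that at some time $x$ is within $r$ of a point $\phi(y)\in\Sigma_F$. Then $y$ has definite thickness, so two noncommuting elements move it a bounded distance. These elements move $\phi(y)$ a bounded distance at all times, and they continue to do the same to $x$. Hence $x$ stays a bounded distance from $\phi(y)$, with a bound depending only on $r$ and $g$. The sets $C_F$ vary continuously, so $x$ cannot get deep in $C_F$ without first being within $r$ of $\Sigma_F$. This proves the claim for a suitable $r'$.

Thus $\Phi(c)$ is $\epsilon/2$-thick and is covered by $O(m)$ balls. Since $\Phi$ is injective, the preimage of $\Phi(c)$ under $\Phi\circ\phi|_{S_0}$ is still $\partial c^*$. Let $\phi'$ be the map at the final time. By the last paragraph, the straight homotopy from $\Phi\circ\phi$ to $\phi'$ has bounded tracks on $S_0$. Displacement functions are convex, so this homotopy keeps $\partial S_0$ in the $2\lambda\eta_0$-thin part, away from $\Phi(c)$. Add to $c^*$ the projection to $S_0$ of the preimage of $\Phi(c)$ under the homotopy, and retract to $S_1$. By ($*$), the resulting marked cycle has size $O(m)$.
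\end{proof}

\begin{proof}[Proof of theorem \ref{B}]
With $R$ as in \ref{carry}, join $X_0$ to $X$ by the path of theorem \ref{paths}. Cut it into at most $1+C(n,R)/\vartheta$ parts, each of $R$-length at most $\vartheta$. Each part multiplies the size of the marked cycle by a factor depending only on $g$. The translation length of $\gamma$ in $N$ is at most twice the final size, and so it is at most $K(g)$ times the length of the given curve.
\end{proof}

\end{document}
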